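# Local resolution by smooth blowups in large characteristic

Claude

*Autonomous unpublished manuscript*

Hironaka's theorem makes two assertions. A singular variety has a resolution, and this resolution can be reached by blowing up smooth centers, one after the other. In positive characteristic, proofs of the first assertion have recently been announced. The present paper concerns the second.

Encinas and Hauser arranged the proof in characteristic zero so that the characteristic enters only once, in the choice of a hypersurface of maximal contact. Such a hypersurface need not exist when the order of an ideal reaches $p$. It may therefore seem useless to take $p$ large in comparison with the dimension, since the dimension does not bound the orders.

However, the Cartier operator replaces an equation of any order by polynomials of a fixed degree $L<p$. The price is an error, which is relatively small when $L$ is large. An induction that lowers the order by one unit at a time cannot absorb this error. We construct an induction that lowers the order by a fixed proportion. It gives embedded resolution by smooth blowups along every valuation, as soon as $p$ exceeds a bound depending only on the dimension.

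Keywords: Resolution of singularities, local uniformization, positive characteristic.

AMS Classification: 14E15, 14B05, 13A18, 13A35

## The result

Let $k$ be an infinite perfect field of characteristic
$$p>10^{11\cdot 2^n}.$$
Let $O$ be a regular local ring of dimension at most $n$, essentially of finite type over $k$. Let $\mathfrak q$ be a prime ideal of $O$, and let $\zeta$ be any valuation of $\operatorname{Frac}(O/\mathfrak q)$ centered at the maximal ideal. A *blowup along $\zeta$* has as its center an ideal generated by two members of a regular system of parameters, not both in $\mathfrak q$. It replaces $O$ by the local ring of the blowup at the center of $\zeta$.

**Theorem.** *For every $f\in O\setminus\mathfrak q$ there is a birational extension $O\to O'$ with the following properties.*

> *Explicitness.* $O\to O'$ is a finite composition of blowups along $\zeta$.
>
> *Embeddedness.* $O'$ has a regular system of parameters $(z,x)$ such that $z$ generates the strict transform of $\mathfrak q$ and the exceptional locus is defined by a monomial in $x$.
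>
> *Monomiality.* $f$ is a unit times a monomial in $x$.

There is no condition on degrees or orders, nor on the rank, value group, residue field or defect of $\zeta$.

**Corollary.** *Let $J$ be a nonzero coherent ideal on a smooth $k$-variety $Y$ of dimension $n$. There are finitely many morphisms $Y_i\to Y$, each a composition of open immersions and blowups in smooth centers, such that every valuation of $k(Y)$ with a center on $Y$ has a center on some $Y_i$. On each $Y_i$ the ideal $J$ is invertible, and its divisor together with the exceptional locus has simple normal crossings.*

<small>To deduce this, apply the theorem with $\mathfrak q=0$ to the product of local generators of $J$, and then principalize the resulting monomial ideal. The conclusion spreads to a neighborhood of the center, and the Riemann–Zariski space of $Y$ is quasi-compact.</small>

In characteristic zero, local uniformization is due to Zariski [Za] and the global theorem to Hironaka [Hi]; see [EH]. In characteristic $p$, blowups in regular centers are known to principalize ideals in dimension at most three and to resolve surfaces [Ab, CP1, CJS]; see also [CPS]. Threefolds are resolved in [CP2], by a morphism which is not constructed as a sequence of such blowups. In higher dimension, local uniformization is established for Abhyankar valuations [KK, Cu] and after an inseparable extension [Te1]. Zariski's reduction of the multiplicity works for defectless projections [CM]. The usual resolution invariant can increase without bound [HP].

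Perry and Schreieder [PS] sketch a proof that resolutions exist when $p$ is large relative to the dimension. They also report an anonymous formalized proof of resolution in every positive characteristic, which we know only through their report. The preprint [Ti] claims a canonical embedded resolution in every characteristic; we have not verified it. None of these three works is used here. The contribution of the theorem is *explicitness*. Apart from the claim in [Ti], we know of no earlier proof of this property for arbitrary valuations in arbitrary dimension.

The theorem falls short of a strong resolution in the sense of [EH]. It is local, it is not equivariant, and it excludes small $p$. The centers are smooth, but are not claimed to be equimultiple or transversal to the exceptional locus.

Superscripts refer to the appendix, where the origins of the ideas are indicated.

## Idea of proof

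Suppose that $\zeta$ has rank one. We regard $f$ as the function $\psi(v)=v(f)$ on a space of auxiliary valuations. When $f$ is a monomial, this function is constant. We shall make its slope arbitrarily small, and call this *attenuation*. Since orders are integers, a small enough slope makes $f$ a monomial.

Choose a coordinate $w$ and project along it. The valuations above a valuation $\nu$ of the base form a tree of discs. Rescale $\psi$ so that its order is close to $L$. The discs where its slope exceeds roughly $L/2$ then form a single path. This path takes the place of the hypersurface of maximal contact. Its length, suitably weighted, is a function $\Psi(\nu)$ on the base, and takes the place of the coefficient ideal.

The function $\Psi$ does not come from an ideal. For $f=w^p-F$, it measures how well $F$ can be approximated by $p$-th powers. We therefore work with functions that come from ideals only up to a multiple of the log discrepancy. The multiple is their *tolerance*. The main point is that $\Psi$ has tolerance at most $3L$, while its natural size is $L^2$. This is proved by expressing $\Psi$ through determinants of polynomials produced by the Cartier operator.

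By induction on the dimension, $\Psi$ can be attenuated. The same determinants then show that the path follows a regular hypersurface $w=h$. We blow up along this hypersurface until the path ends or $\zeta$ leaves it. After a second attenuation on the base, the order of $\psi$ has dropped by a fixed factor.

Each blowup of the base adds to the error. For this reason the induction also bounds the total log discrepancy spent, which we call the *cost*.

# CONSTRUCTIONS

## Concepts

Throughout, $q$ denotes a power of $p$. We use the following form of the principalization of monomial ideals [Go].

**(M)** Finitely many monomials in regular parameters of finite value become totally ordered by divisibility after finitely many blowups of pairs of parameters along a given valuation.

A *chart* is a ring
$$R=k'\langle x_1,\dots,x_r,y_1,\dots,y_m\rangle,\qquad r\ge1,$$
with a local homomorphism to the valuation ring of a complete real valued field. Here $k'$ is finitely generated over $k$, and the brackets denote the henselization of the polynomial ring at the origin. The homomorphism induces $\xi:R\to[0,\infty]$. We require the $\xi(x_i)$ to be finite and rationally independent, and write $\Gamma$ for the group they generate. The $x_i$ form the *boundary*. The $y_i$ are the *free coordinates*; they and the coefficient field may be changed at will.

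A nonzero $h\in R$, expanded in $x$, has a unique term $x^a\bar h$ for which $\xi(x^a)$ is least, with $\bar h\in R/(x)$. Set $\eta(h)=\xi(x^a)$. This defines a valuation $\eta=\eta_R$.

Write $R=B\langle w\rangle$, where $w=y_m$ and $B$ is the chart with the other coordinates. The following *steps* ${}^{\langle1\rangle}$ consist of blowups along $\xi$, followed by henselization.

> *Toric step.* Blow up a pair of boundary coordinates. By (M), such steps make any given Laurent monomial of positive value regular. They also bring any given $h\ne0$ into the form $x^ah_1$ with $\eta(h_1)=0$. They will be used without notice.
>
> *Dilatation of radius $t$.* Here $0<t<\xi(w)$ and $t=\xi(x^a)\in\Gamma$. Replace $w$ by $w/x^a$.
>
> *Exit of radius $t=\xi(w)<\infty$.* If $t\notin\mathbb Q\Gamma$, let $w$ join the boundary. Otherwise let $e$ be the order of $t$ modulo $\Gamma$, and let $U=w^e/x^a$ have value zero. Apply (M) to $w^e$ and $x^a$, stopping when a quotient of two parameters has value zero. This quotient is $U^{\pm1}$. The other $r$ parameters form the new boundary, and $x,w$ are monomials in them times powers of $U$. If the residue of $U$ has minimal polynomial $Q$ over $k'$, then $Q(U)$ replaces $w$, and the exit has *index* $e\deg Q$. In all other cases $m$ drops and the index is $\infty$.

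A chart obtained by finitely many steps is *later* than $R$. Its *cost* is the sum of the radii used. If $B'$ is later than $B$, then $B'\langle w\rangle$ is later than $R$.

For $0<\delta\in\Gamma$, set $s=\min(\delta,\xi(y_1),\dots,\xi(y_m))$. A *radial step* performs a dilatation or exit of radius $s$ on every free coordinate, beginning with one of least value. Afterwards $s\in\Gamma$. The new $\eta$ restricts to the monomial valuation $v_s$ with $v_s(x_i)=\xi(x_i)$ and $v_s(y_i)=s$. On $B$ this valuation is written $\nu_s$.

## Valuations

Let $\nu$ be a real valuation, nonnegative on $B$. For $a\in\operatorname{Frac}B$ with $\nu(a)>0$, and for $t\ge0$, the *disc* $(\nu,a,t)$ of *depth* $t$ is the valuation
$$\sum h_j(w-a)^j\longmapsto \min_j\,(\nu(h_j)+jt)$$
of $R$. The coefficients are taken in the completion of $\operatorname{Frac}B$.

Define the sets $\mathcal V(R)$, for all charts at once, as the smallest ones such that:

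- $\eta_R\in\mathcal V(R)$;
- if $R'$ is later than $R$, the restrictions of members of $\mathcal V(R')$ belong to $\mathcal V(R)$;
- if $R=B\langle w\rangle$, the discs over members of $\mathcal V(B)$ belong to $\mathcal V(R)$.

Every $v\in\mathcal V(R)$ is nonnegative on $R$ and satisfies $v(x_i)=\xi(x_i)$. Functions on $\mathcal V(R)$ are pulled back to later charts without change of notation.

Let $K=\operatorname{Frac}R$ have transcendence degree $N$ over $k$. A *frame* at $v$ is a tuple $G=(g_1,\dots,g_N)$ in $R$ whose initial forms are a $p$-basis of the graded field of $v$. The monomials $G^\gamma$ with $0\le\gamma_i<q$ are then a $v$-orthogonal basis of $K$ over $K^q$.

Frames exist at all $v\in\mathcal V(R)$. If $u$ is a $p$-basis of $k'$, then $(x,y,u)$ is a frame at every monomial valuation in these coordinates. If $G$ is a frame at $\nu$ and $a=b_0/b_1$ with $b_i\in B$, then $(G,b_1w-b_0)$ is a frame at $(\nu,a,t)$. Finally, henselization is ind-étale. Passing to it, or to a later chart, thus changes the graded field by a separable algebraic extension, which preserves $p$-bases and their cardinality.

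For a rational $N$-form set $v(h\operatorname{dlog}G)=v(h)$, where $G$ is a frame at $v$. This is independent of $G$, because the derivations $g_i\,\partial/\partial g_i$ do not decrease $v$. For the same reason $v(\operatorname{dlog}G')\ge0$ for every tuple $G'$. Put ${}^{\langle2\rangle}$
$$\omega=\operatorname{dlog}x\wedge dy\wedge\operatorname{dlog}u,\qquad A(v)=A_R(v)=v(\omega)\ge0.$$
The frames above and the description of the steps give
$$A_R(\nu,a,t)=A_B(\nu)+t,\qquad A_R=A_{R'}+\operatorname{cost}(R')\ \text{ on }\mathcal V(R').$$

Let $\mathcal C_q$ be the iterate of the Cartier operator on $N$-forms that extracts $q$-th roots. For every $p$-basis $G$ it sends $\sum h_\gamma^qG^\gamma\operatorname{dlog}G$ to $h_0\operatorname{dlog}G$. Define $\operatorname{Tr}:R\to R$ by $\mathcal C_q(H\omega)=\operatorname{Tr}(H)\,\omega$. Orthogonality gives
$$v(\operatorname{Tr}H)\ge \tfrac1q\,v(H)-\left(1-\tfrac1q\right)A(v).\tag{1}$$
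Given $v$, a frame $G$ at $v$ and $H\neq0$, equality holds after multiplying $H$ by a suitable $G^\gamma$ with $0\le\gamma_i<q$. Namely, choose $\gamma$ so that the dominant term of $H\omega$ acquires exponents divisible by $q$.

## Potentials

A *gauge* is a function $\sigma(v)=\sum r_i\,v(h_i)$ on $\mathcal V(R)$, with finitely many real $r_i\ge0$ and nonzero $h_i\in R$. Nonnegative constants are gauges. Set $\operatorname{ord}\sigma=\sum r_i\operatorname{ord}\bar h_i$. A function is *supported* at $v_0$ if its value there is the infimum of $\sigma(v_0)$ over all gauges $\sigma$ that majorize it on $\mathcal V(R)$.

For a frame $G$ at $v_0$ put
$$D_G(v)=v(g_1\cdots g_N)-A(v).$$
Write $dg_1\wedge\dots\wedge dg_N=J_G\,\omega$. Then $v(J_G)\ge D_G(v)$, with equality at $v_0$. Thus $D_G$ is supported at $v_0$.

A real function $\psi$ on $\mathcal V(R)$ is a *potential of tolerance $\kappa$* ${}^{\langle3\rangle}$ if the following holds on $R$ and on every later chart. There is a constant $c\ge0$, depending only on $\psi$ and the chart, such that
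$$\psi+c+\kappa D_G$$
is supported at $v_0$, for every $v_0$ and every frame $G$ at $v_0$.

The functions $v(f)$ and the constants have tolerance $0$. The tolerance may always be increased. It is additive under sums, scales with positive multiples, and is preserved by finite minima.

A potential has *slope* $\le\varepsilon$ on $R$ if $\psi\le\psi(\eta)+\varepsilon A$. It has *order* $\le d$ on $R$ if for every $\tau>0$ there is a gauge $\sigma$ with
$$\operatorname{ord}\sigma\le d+\tau,\qquad \psi-\psi(\eta)\le\sigma-\sigma(\eta)+\kappa A+\tau.$$

Set $C_0=1$ and $C_m=10^{20}m^2C_{m-1}^2$. Then $C_m<10^{21\cdot2^m}$, so our hypothesis gives $p>2mC_m$ for $m\le n-1$.

**Attenuation.** *Let $R$ have at most $m\le n-1$ free coordinates, and let $\psi$ be a bounded potential of tolerance $\kappa$. Let $\varepsilon>0$ with $\varepsilon\ge C_m\kappa$, and let $0<\delta\in\Gamma$. Then $\psi$ has slope $\le\varepsilon$ on a later chart of cost at most*
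$$C_m\left(\frac{\sup\psi-\psi(\eta)}{\varepsilon}+\delta\right).$$

# PROOFS

## Logical structure

*"Monotonicity"* and *"Order after a step"* collect the elementary properties of potentials. *"Heavy discs"* and *"Descent of potentials"* construct $\Psi$ and prove that it is a potential. *"Contact hypersurface"* finds $w=h$ once $\Psi$ has small slope.

In *"Decrease of order"*, attenuation with fewer free coordinates is used to lower the order. This gives the induction step in *"Proof of attenuation"*. The last two sections deduce the theorem.

## Monotonicity

Let $\psi$ be a potential of tolerance $\kappa$ on $R$. In (a) and (b), write $R=B\langle w\rangle$.

(a) *The function $t\mapsto\psi(\nu,a,t)$ is concave and nondecreasing.*

The frame $(G,b_1w-b_0)$ serves for all $t$, and its function $D$ is constant along the path. Up to a constant, $\psi$ is therefore an infimum of gauges along the path. Gauges are concave and nondecreasing there.

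(b) *For fixed $t\ge0$, the function $\nu\mapsto\psi(\nu,0,t)$ is a potential of tolerance $\kappa$ on $B$.*

Indeed $D_{(G,w)}(\nu,0,t)=D_G(\nu)$. In a gauge supporting at $(\nu_0,0,t)$, replace each function by a term of its expansion in $w$ that attains its value there. This gives the required gauge on $B$. The same argument applies on later charts.

(c) *One has $\psi\ge\psi(\eta)$.*

For discs this follows from (a), from (b) with $t=0$, and from induction on $m$. After a step, the new $\eta$ restricts to a disc or to the old $\eta$. Hence $\psi(\eta)$ does not decrease on passing to later charts. Induction on the construction of $\mathcal V(R)$ proves the assertion.

(d) *Order $\le d$ implies slope $\le d+\kappa$.*

It suffices to prove $v(h)\le\eta(h)+oA(v)$, where $o=\operatorname{ord}\bar h$. This is clear for $o=0$. Otherwise let $j=\lfloor(q-1)/o\rfloor$. Then $\bar h^j\notin(y_1^q,\dots,y_m^q)$. So there are $b\in k'\langle y\rangle$ and $\gamma$ such that $g=\operatorname{Tr}(x^\gamma bh^j)$ has $\bar g=1$ and $q\,\eta(g)=\xi(x^\gamma)+j\eta(h)$. Since $v(g)=\eta(g)$, formula (1) gives $j(v(h)-\eta(h))\le qA(v)$. Let $q$ tend to infinity.

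## Order after a step

Perform a dilatation or exit of radius $t$ on $w$. Then perform a radial step of radius $s$ on the other free coordinates, and call the result $R'$. Write $\psi(s,t)=\psi(\nu_s,0,t)$ and $\psi(0,t)=\psi(\eta_B,0,t)$. For any $0\le t^-<t<t^+$ set
$$d_y=\frac{\psi(s,t)-\psi(0,t)}s,\qquad d^\pm=\frac{\psi(s,t^\pm)-\psi(s,t)}{t^\pm-t}.$$

*On $R'$ the order of $\psi$ is at most $d_y+d^-$. For an exit of index $\iota$, it is at most $d_y+(d^--d^+)/\iota$.*

The valuation $\eta_{R'}$ restricts to $v=(\nu_s,0,t)$. The $v$-initial form of $h\in R$ is a polynomial in the free coordinates. Let $a$ be its total degree in $y_1,\dots,y_{m-1}$. Let $b^-$ and $b^+$ be its largest and smallest exponents of $w$.

After the step on $w$, each nonzero coefficient of a monomial in the other free coordinates has order at most $b^-$. For an exit, it has order at most $(b^--b^+)/\iota$. A further step turns a polynomial of degree $j$ in $y_i$ into an element whose order is at most $j$ plus the order of its leading coefficient. Follow a lexicographically leading monomial through these steps. On $R'$ this gives $\operatorname{ord}\bar h\le a+b^-$, and for an exit $\operatorname{ord}\bar h\le a+(b^--b^+)/\iota$.

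Now take the frame $G=(x,y,u)$ and a gauge $\sum r_iv(h_i)$ supporting $\psi+c+\kappa D_G$ at $v$ with small error. The function $D_G$ is constant on the monomial valuations. Comparing values at $(0,t)$, $(s,t^-)$ and $(s,t^+)$ gives, up to arbitrarily small errors,
$$\sum r_ia_i\le d_y,\qquad \sum r_ib_i^-\le d^-,\qquad \sum r_ib_i^+\ge d^+.$$
On $\mathcal V(R')$ we have $D_G\ge D_G(v)-A_{R'}$. This proves the assertion.

The same argument applies to a radial step of radius $s$ on all free coordinates. *After such a step, $\psi$ has order at most $(\psi(v_s)-\psi(\eta_R))/s$, and each nonzero $h\in R$ satisfies $\operatorname{ord}\bar h\le(v_s(h)-\eta_R(h))/s$.*

## Heavy discs

In this section and the next two, $P\in B[w]$ is a distinguished polynomial of degree $L$ with $14\le L<p$. Moreover $\varphi$ is a bounded potential of tolerance $1/4$ on $R=B\langle w\rangle$, with
$$0\le\varphi(v)\le v(P).$$
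Let $c$ be its constant on $R$. "All discs" will include the discs of $B'\langle w\rangle$ for all later charts $B'$.

Fix $\nu_0\in\mathcal V(B)$ and a frame $G$ of $B$ at $\nu_0$. Write $D=D_G$. An *estimate* consists of a nonzero $g\in R$, a number $0\le\theta\le4$ and a gauge $\chi$ on $B$ such that
$$\operatorname{sl}(v):=v(g)+\chi(\nu)+\theta t-\varphi(v)-c-2D(\nu)\ge0\tag{2}$$
for all discs $v=(\nu,a,t)$. We call $\operatorname{sl}$ its *slack*. One estimate is $(P,\,0,\,c+2\nu(J_G))$.

Two operations will be used repeatedly.

*Division.* Write $g=QP+g_1$ with $\deg g_1<L$. The coefficients of $Q$ lie in the ideal generated by those of $g$. Hence (2) at $t=0$ gives $v(Q)+\chi\ge c+2D$. Thus $QP$, and with it $g_1$, satisfies (2). Moreover, at any given disc over $\nu_0$, either $g_1$ or the estimate given by $P$ has slack no greater than that of $g$. The inequality passes to $g_1$ equally well for larger $\theta$ and for other coefficients of $D$.

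*Extraction of roots.* For $g'=\operatorname{Tr}(G^\gamma H)$ set $\chi'=\sum_i\frac{q-1-\gamma_i}q\,\nu(g_i)$. By (1),
$$v(g')+\chi'(\nu)\ge\tfrac1q\,v(H)+\left(1-\tfrac1q\right)(D(\nu)-t).\tag{3}$$

Let $z$ be a point of the closed unit disc in a valued extension of $(\operatorname{Frac}B,\nu_0)$. Define
$$E(z,t)=\inf\big[(\nu_0,z,t)(g)+\chi(\nu_0)+\theta t\big]-c-2D(\nu_0),$$
where the infimum runs over the estimates with $g\in B[w]$ of degree at most $L$. The function $E(z,\cdot)$ is concave, nondecreasing and zero at $0$. It is at most the value of $P$. It is at least $\varphi$ on all discs over $\nu_0$.

Call the disc $(z,t)$, with $t>0$, *heavy* if the right derivative of $E(z,\cdot)$ at $t$ exceeds $L/2+5$.

*The heavy discs have centers in $\operatorname{Frac}B$ and are totally ordered by inclusion. On them, $E=\varphi$.*

An estimate that nearly attains $E$ at a heavy disc has more than $L/2$ roots in the open subdisc containing $z$. Two disjoint heavy discs would give two such subdiscs of the disc where they separate. This is impossible in degree at most $L$. The count also shows that the roots in a heavy disc form a set stable under conjugation over the completion of $\operatorname{Frac}B$. There are fewer than $p$ of them. Their mean therefore lies in the disc and in that completion, and can be approximated in $\operatorname{Frac}B$. The center has positive value because $P$ is distinguished.

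By continuity, it suffices to prove $E=\varphi$ at a heavy disc $v_0=(\nu_0,a,t)$ with $t$ outside the rational span of the value group of $\nu_0$. Take an estimate $(g,\theta,\chi)$ nearly attaining $E$ there. The initial form of $g$ is a multiple of $(w-a)^\mu$ with $4\le\mu<p$. So $(G,g)$ is a frame at $v_0$. There is thus a gauge
$$\sum r_i\,v(h_i)\ge\varphi(v)+c+\tfrac14\,(D(\nu)+v(g)-t)$$
with arbitrarily small error at $v_0$. For large $q$ put
$$H=\prod_i h_i^{\lceil3qr_i/5\rceil}\cdot\prod_{j=1}^{\lceil q/4\rceil}g^{[k_j]},\qquad 0\le k_j\le4,$$
where $g^{[k]}$ is the Hasse derivative in $w$. On all discs $v(g^{[k_j]})\ge v(g)-k_jt$, with equality at $v_0$. Choose $k=\sum k_j<q$ so that the exponent of $w-a$ in the initial form of $H$ is $-1$ modulo $q$. Substituting (2) gives
$$\tfrac1q\,v(H)+\tfrac25\chi\ \ge\ \varphi+c+\tfrac{19}{20}D-\left(\tfrac3{20}+\tfrac25\theta+\tfrac kq\right)t+\tfrac25\operatorname{sl},$$
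again with arbitrarily small error at $v_0$.

Use the frame $(G,w-a)$ in (1). By the choice of $k$, no power of $w-a$ is needed to obtain equality. Hence some $\gamma$ gives equality in (3) at $v_0$. The resulting coefficient of $D$ is less than $2$, and we raise it to $2$ by adding a multiple of $\nu(J_G)$. The resulting coefficient of $t$ is at most $\frac3{20}+\frac85+2<4$.

We have obtained a new estimate. Its slack at $v_0$ is at most $\frac25\operatorname{sl}(v_0)$, up to an arbitrarily small error. By division we may assume that it has degree at most $L$. Therefore $E-\varphi\le\frac25(E-\varphi)$ at $v_0$, and $E=\varphi$ there.

Let $T$ be the supremum of the depths of the heavy discs, with $T=0$ if there are none. It is finite because $\varphi$ is bounded. Let $\pi(t)$ be the value of $\varphi$ at the heavy disc of depth $t$, extended continuously to $[0,T]$ with $\pi(0)=0$. This function is concave, with slopes at most $L$. For integers $j\ge L/2+5$, define
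$$\Phi_j(\nu)=\sup_{a,t}\,\big(\varphi(\nu,a,t)-jt\big),\qquad \Psi_j=\sum_{i\ge j}\Phi_i .$$
The sum is finite, since $\Phi_i=0$ for $i\ge L$. As $\varphi\le E$, with equality on heavy discs,
$$\Phi_j(\nu_0)=\max_{0\le t\le T}\,(\pi(t)-jt).$$
The same argument shows that allowing centers from later charts does not change the supremum. So $\Phi_j$ and $\Psi_j$ are compatible with passage to later charts of $B$.

## Descent of potentials

Fix an integer $\lambda$ with $L/2+7\le\lambda\le L$. A polynomial $g\in B[w]$ of degree less than $L$ and a gauge $\chi$ on $B$ form a *fitting pair* if, on all discs,
$$v(g)+\chi(\nu)+\lambda t\ge\varphi(v)+c+3D(\nu).$$
Given fitting pairs $(g_i,\chi_i)$ for $0\le i<L$, let $\Delta_j\in B$ be the determinant of the coefficients of $w^j,\dots,w^{L-1}$ in $g_j,\dots,g_{L-1}$ ${}^{\langle4\rangle}$.

*For all $\nu$ and $j$,*
$$\nu(\Delta_j)+\sum_{i\ge j}\chi_i(\nu)\ \ge\ \Psi_{\lambda+j}(\nu)+(L-j)(c+3D(\nu)).\tag{4}$$
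*The pairs can be chosen so that, for all $j$, the error at $\nu_0$ is arbitrarily small. Consequently $\Psi_\lambda$ is a potential of tolerance $3L$ on $B$.*

Let $\tau>0$. Let $\alpha\in\operatorname{Frac}B$ be a center of a heavy disc over $\nu$ of depth greater than $T-\tau$, with $\alpha=0$ if $T=0$. Write $g=\sum a_i(g)(w-\alpha)^i$. Evaluating a fitting pair along the heavy discs gives
$$\nu(a_i(g))+\chi(\nu)-c-3D(\nu)\ge\Phi_{\lambda+i}(\nu)-L\tau.\tag{5}$$
The determinant $\Delta_j$ is unchanged by a translation of $w$. Expanding it and letting $\tau$ tend to zero proves (4).

From now on $\alpha$ refers to $\nu_0$. Let $\ell$ be a linear form on $(\operatorname{Frac}B)[w]$ that vanishes on the multiples of $P$. Put $\ell_i=\ell((w-\alpha)^i)$, and suppose that $\ell_j\ne0$ for some $j<L$. We claim that there is a fitting pair with
$$\nu_0(\ell(g))+\chi(\nu_0)-c-3D(\nu_0)\le\nu_0(\ell_j)+\Phi_{\lambda+j}(\nu_0)+3L\tau.\tag{6}$$

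This claim suffices. Choose $g_{L-1},\dots,g_0$ in this order. At stage $j$, let $\ell$ be $\Delta_j$ as a function of the remainder of $g_j$ modulo $P$. Then $\ell_j=\Delta_{j+1}$, where $\Delta_L=1$, and adding the inequalities (6) gives the assertion.

*First step: a pointwise bound.* For each $z$, the function $E(z,\cdot)$ is the infimum of the affine functions
$$t\longmapsto\nu_0(g^{[k]}(z))+\chi(\nu_0)-c-2D(\nu_0)+(\theta+k)t.$$
The maximum of $E(z,t)-(\lambda-1)t$ is reached at $t=0$ or as a limit along heavy discs containing $z$. It is therefore at most
$$\Phi_{\lambda+j}(\nu_0)+(j+1)\big(\min(\nu_0(z-\alpha),T)+\tau\big).$$
Lowering $\lambda-1$ slightly changes this maximum only slightly, since $T$ is finite. Apply the separation theorem in the plane to the pairs (slope, intercept) of the affine functions. It gives a rational convex combination with slope less than $\lambda-1$, whose intercept exceeds the displayed bound by less than $\tau$.

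Such a combination corresponds to a product of polynomials $g^{[k]}$. The strict bound on its intercept is an open condition on $z$ in the Berkovich unit disc, and this disc is compact [Be]. We thus obtain an integer $l$, finitely many $H_i\in B[w]$, and gauges $\chi_i'$ on $B$ with
$$\tfrac1l\,v(H_i)+\chi_i'+(\lambda-1)t\ge\varphi+c+2D\quad\text{on all discs}.\tag{7}$$
For every $z$ in the unit disc, they satisfy
$$\min_i\Big[\tfrac1l\,\nu_0(H_i(z))+\chi_i'(\nu_0)-c-2D(\nu_0)\Big]\le\Phi_{\lambda+j}(\nu_0)+(j+1)\min(\nu_0(z-\alpha),T)+2L\tau.\tag{8}$$
We include $P^l$ among the $H_i$.

*Second step: integral dependence.* Let $F$ be an algebraically closed valued extension of $\operatorname{Frac}B$ with value group $\mathbb R$ and valuation ring $F^\circ$. Choose $e_i,e\in F$ of values $l(\chi_i'(\nu_0)-c-2D(\nu_0))$ and $l(\Phi_{\lambda+j}(\nu_0)+2L\tau)$, respectively. By (7) at $t=0$, the $e_iH_i$ generate an ideal $I$ of $F^\circ[w]$.

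The element $e(w-\alpha)^{l(j+1)}$ is integral over $I$, by the valuative criterion. For valuation rings containing $F$, use that the $H_i$ have no common zero. For valuation rings dominating $F^\circ$, use (8), which holds in every valued extension by the model completeness of algebraically closed valued fields [Ro].

Hence there is a constant $k_0$ such that, for large $q$ and $k=\lfloor(q-1)/l\rfloor$,
$$e^k(w-\alpha)^{qj+q-1}\in I^{k-k_0}.$$

*Third step: extraction of roots.* Apply the $F$-linear form
$$\ell^{(q)}(H)=\sum_i\ell_i^{\,q}\,a_{qi+q-1}(H)$$
to this relation. By the ultrametric inequality there is a product $H$ of a power of $w$ and $k-k_0$ of the $H_i$ for which
$$\tfrac1q\,\nu_0(\ell^{(q)}H)+\chi''(\nu_0)-\vartheta\,(c+2D(\nu_0))\le\nu_0(\ell_j)+\Phi_{\lambda+j}(\nu_0)+2L\tau.$$
Here $\chi''$ is $l/q$ times the sum of the corresponding $\chi_i'$, and $\vartheta=l(k-k_0)/q\le1$ tends to $1$. By (7),
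$$\tfrac1q\,v(H)+\chi''+(\lambda-1)t\ge\vartheta\,(\varphi+c+2D).$$

Put $g=\operatorname{Tr}(G^\gamma H)\in B[w]$. Since $\omega_R=\pm\,\omega_B\wedge d(w-\alpha)$, we have
$$\ell(g)=\operatorname{Tr}_B\big(G^\gamma\ell^{(q)}(H)\big).$$
Choose $\gamma$ so that (1), applied on $B$ to the right side, is an equality at $\nu_0$. Now use (3). Add the constant $(1-\vartheta)(c+\sup\varphi)$ to the gauge, and raise the coefficient of $D$ to $3$ by means of $J_G$. Finally divide by $P$, which does not change $\ell(g)$. The result is a fitting pair, and it satisfies (6) for large $q$.

## Contact hypersurface

Let $W$ be a positive integer with $\lambda_1:=\lambda+2W\le L$. Perform a radial step $B\to B^+$ of radius $s$, and take $\nu_0=\nu_s$. Let $T_1$ be the length of the initial interval on which the slope of $\pi$ exceeds $\lambda_1$.

*Suppose that $\Psi_{\lambda+W}(\nu_s)-\Psi_{\lambda+W}(\eta_B)<W^2s$. Then, after toric steps, there is $h\in B^+$ with $\eta(h)>0$ and*
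$$\varphi(\eta_{B^+},h,t)=\pi(t)\qquad(0\le t\le T_1).$$

If $T_1=0$, take $h=0$. Otherwise apply the preceding section with the frame $(x,y,u)$ of $B$, and put $\Delta=\Delta_W$. The function $D$ has the same value at $\nu_s$ and at $\eta_B$. For small $\tau$, (4) thus gives $\nu_s(\Delta)-\eta_B(\Delta)<W^2s$. By *"Order after a step"*,
$$\operatorname{ord}\bar\Delta<W^2\quad\text{on }B^+.$$

Let $Z(z)\in B[z]$ be the determinant of the coefficients of the $L$ polynomials
$$(w-z)^Ww^i\quad(0\le i<W),\qquad g_W,\dots,g_{L-1}.$$
We may replace $w^i$ by $(w-\alpha)^i$ and expand in powers of $w-\alpha$. In the Laplace expansion along the first $W$ rows, the first $W$ columns contribute
$$\Delta\,(\alpha-z)^{W^2}.\tag{9}$$

Let $t=\nu_0(z-\alpha)<T_1$. We have $\Phi_i(\nu_0)-\Phi_{i+1}(\nu_0)\ge T_1$ for $\lambda\le i<\lambda_1$. Combine this with (5) and the near equality in (4). It follows that every other term of the expansion exceeds (9) in value by at least $T_1-t-\tau'$, where $\tau'$ tends to zero with $\tau$. Thus (9) is the initial term of $Z(z)$ whenever $t<T_1-\tau'$. This holds for $z$ in any valued extension.

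Consequently $Z$ has degree $W^2$ and leading coefficient $\pm\Delta$. All its roots lie in the heavy disc of depth $T_1-\tau'$. As $p\nmid W$, so does their mean $\alpha_\tau\in\Delta^{-1}B$.

Gauges are nonnegative, so $\nu_0(\Delta)$ stays bounded as $\tau$ tends to zero. On $B^+$, the initial exponent of $\Delta$ in $x$ therefore lies in a fixed finite set. After toric steps that do not depend on $\tau$, all $\alpha_\tau$ lie in the localization $B^+_{(x)}$. The values of $\eta$ on this ring belong to a finitely generated semigroup. Some interval $[T_1-\tau_0,T_1)$ contains none of them.

Once $\tau'<\tau_0$, the differences of the $\alpha_\tau$ thus have value at least $T_1$. Fix such an $\alpha_\tau$. It lies in all heavy discs of depth less than $T_1$.

Start with $h=0$. If $\eta(\alpha_\tau-h)<T_1$, then (9) applies to $Z(h)\in B^+$. Let $\beta\in\operatorname{Frac}(B^+/(x))$ be the initial coefficient of $\alpha_\tau-h$. We find that $\bar\Delta\,\beta^{W^2}$ lies in the factorial ring $B^+/(x)$. Since $\operatorname{ord}\bar\Delta<W^2$, the denominator of $\beta$ is a unit. We can therefore add the initial term of $\alpha_\tau-h$ to $h$. After finitely many corrections, $\eta(\alpha_\tau-h)\ge T_1$, as required.

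## Decrease of order

Assume attenuation for fewer than $m$ free coordinates. Set
$$C=C_{m-1},\quad C'=4\cdot10^6mC,\quad C''=10^8mCC',\quad W=20C'',\quad L=1000W.$$
Then $10L\le C_m<p$. Put $\lambda_1=L-20W$, $\lambda_2=L-19W$ and $\lambda=\lambda_1-2W$.

*Let $R$ have between $1$ and $m$ free coordinates. Let $\psi$ be a bounded potential of tolerance $1/4$ and order $\le L-2W$, with $\psi(\eta)=0$. Let $0<\delta\in\Gamma$ and $S_0=\min(\delta,\min_i\xi(y_i))$. Then there are $S\ge S_0$ and a later chart $R'$ of cost $\le C''S$ on which $\psi$ has order $\le L-6W$. Moreover, either $\psi(\eta_{R'})\ge245WS$, or $S=S_0$ and $\psi(\eta_{R'})\ge\psi(v_{S_0})$* ${}^{\langle5\rangle}$.

Suppose first that $w$ is the only free coordinate and $S_0\notin\Gamma$. Then $S_0=\xi(w)$, and the exit has index at least $2$. By (d) we have $d^-\le L$, so the new order is at most $L/2$. We exclude this case from now on.

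*Preparation.* Choose a gauge $\sum r_iv(h_i)$ as in the definition of order, with $\tau\le\min(1,S_0/2)$. Make a generic linear change of the free coordinates. Each $h_i$ is then a monomial times a unit times a distinguished polynomial $P_i\in B[w]$ of degree $\operatorname{ord}\bar h_i$. If $B$ has free coordinates, one of them has the least value among all free coordinates.

For large $q$, multiply $\prod P_i^{\lceil1.001\,qr_i\rceil}$ by a power of $w$ to obtain a distinguished polynomial $H$ of degree $qL+q-1$. Let $b$ be the product of the $(q-1)$-th powers of the free coordinates of $B$. The map $\operatorname{Tr}_B(b\,\cdot\,)$ sends $1$ to $1$ and preserves the maximal ideal. So $P=\operatorname{Tr}(bH)$ is distinguished of degree $L$. By (1),
$$1.001\,\psi(v)\le v(P)+2A_R(v)+S_0.\tag{10}$$
Perform a radial step of radius $S_0$ on $B$. Now $S_0\in\Gamma$. We keep the letter $B$ for the successive charts of the base.

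*Choice of the scale.* We maintain $S\in\Gamma$ and $h_0\in B$ with $\eta(h_0)>0$ and $\xi(w-h_0)\ge S$. Initially $S=S_0$ and $h_0=0$. Put
$$\varphi=\min(\psi,\ v(P),\ 5LS).$$
The potential $\Psi_{\lambda_1-W}+\Psi_{\lambda_1}$ has tolerance $6L$ and values in $[0,10L^2S]$. Attenuate it on $B$ with $\varepsilon=W^2/(2mC')$ and $\delta=S$. By (c), each summand then has slope at most $\varepsilon$. Follow this by a radial step of radius at most $S$. The two operations cost at most $3\cdot10^7mCC'S$.

*"Contact hypersurface"* now provides $h$, $\pi$ and $T_1$. Set $t_\xi=\xi(w-h)$. If $\min(t_\xi,T_1)\ge2S$, replace $(S,h_0)$ by $(2S,h)$ and start this paragraph again. After such a replacement $\psi(\eta_B,h_0,S)\ge\lambda_1S$. Since $\psi$ is bounded, we eventually have
$$\min(t_\xi,T_1)<2S.$$
The cost so far is at most $6\cdot10^7mCC'S+mS$. The remaining operations will cost at most $6C'S+4S$. The total is therefore at most $C''S$.

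Let $\bar\lambda$ be the mean of the integers $\lambda_1\le j<\lambda_2$. Let $U(t)$ be the mean of the functions $\Phi_j(\eta_B)+jt$ over these integers. After the radial step, $\Psi_{\lambda_1}$ has order at most $W^2/(2C')$. By (d), its slope is at most $W^2/(2C')+3L$. By (c), $\Psi_{\lambda_2}\ge\Psi_{\lambda_2}(\eta_B)$. Subtracting and dividing by $W$ gives, on all discs,
$$\varphi(\nu,a,t)\le U(t)+\varepsilon'A_B(\nu),\qquad \varepsilon'=\frac W{2C'}+3000<\frac W{C'}.\tag{11}$$
Below, $A_B$ and $\eta_B$ refer to this chart.

*Second attenuation.* Let $s_*$ be the infimum of the radii of radial steps of $B$. It is zero if $\Gamma$ is dense. If $\Gamma$ is cyclic, it is attained and is at most the positive generator. In either case $s_*\le S$.

Let $h'\in B$ with $\eta(h')>0$, and let $t$, $\rho$ and $M$ satisfy
$$s_*<10^6\rho,\qquad M-\psi(\eta_B,h',t)\le3L\rho.$$
To *attenuate at $(h',t)$* means the following. Perform a radial step on $B$ of some radius $\delta'<10^6\rho$. Attenuate $\min(\psi(\cdot,h',t),M)$, which is a potential by (b), using $\varepsilon=W/m$ and $\delta'$. Then choose the radius $s\le\delta'$ of a further radial step. We obtain
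$$A_B(\nu_s)\le\big(2\cdot10^6m+C(3000m+10^6)\big)\rho\le C'\rho.$$
If $\psi(\nu_s,h',t)<M$, then $d_y\le W$ in *"Order after a step"*, applied to the coordinate $w-h'$.

*The short case: $\min(t_\xi,T_1)\le S/4$.* Attenuate at $(h_0,S)$ with $\rho=S$ and $M=LS$. We claim that
$$\varphi(\nu_s,h_0,S)\le(L-8W)S.$$

If $T_1\le S/2$, use $\Phi_j(\eta_B)\le(L-j)T_1$ for $j\geq\lambda_1$. It gives $U(S)\le(L+\bar\lambda)S/2\le(L-9W)S$, and the claim follows from (11).

Otherwise $t_\xi\le S/4$, so $\nu_s(h-h_0)\le\xi(h-h_0)\le S/4$. The value of $P$ at $(\nu_s,h,S/2)$ is at least $\lambda_1S/2$. Hence at least $2\lambda_1-L=960W$ roots $z$ of $P$ satisfy $\nu_s(z-h)>S/4$. Each of them contributes at most $S/4$ to the value of $P$ at $(\nu_s,h_0,S)$. That value is thus at most $LS/2$, which proves the claim.

By (10), $\psi(\nu_s,h_0,S)\le(L-7W)S$. Perform the dilatation or exit of radius $S$ on $w-h_0$, and then the radial step. With $t^-=0$, the new order is at most $W+(L-7W)$. By monotonicity, $\psi(\eta_{R'})$ is at least $\lambda_1S$ if $S>S_0$, and at least $\psi(v_{S_0})$ if $S=S_0$.

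*The long case: $\min(t_\xi,T_1)>S/4$.* We shall perform a dilatation or exit on $w-h$ of some radius $t\in(S/4,4S]$. At the discs $(\nu,h,t)$ we have
$$245WS=\lambda_1S/4\le\varphi\le v(P)\le4LS.$$
Where $A_R\le C''S$, (10) therefore gives $\psi=\varphi$ at these discs. This proves the last assertion of the statement. It also gives $d^-\le L$ for $t^-=0$.

Put $\operatorname{gap}(t)=U(t)-\varphi(\eta_B,h,t)$. This function is nonnegative and $L$-Lipschitz. The order drops in each of two situations.

**(I)** *There is $t'\ge0$ such that $\rho=|t'-t|\le6S$ satisfies $s_*<10^6\rho$ and $\operatorname{gap}(t')\le2W\rho$. Moreover, $t'<t$ or the step is an exit.*

Attenuate at $(h,t)$ with $M=U(t)+W\rho$. By (11), $\psi(\nu_s,h,t)<M$. By monotonicity, $\psi(\nu_s,h,t')\ge U(t')-2W\rho$. If $t'<t$, this gives $d^-\le\bar\lambda+3W$, so the new order is at most $L-15W$. If $t'>t$, it gives $d^+\ge\bar\lambda-3W$, so the new order is at most $24W$.

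**(II)** *The step is an exit of index at least $2$, and $\operatorname{gap}(t)\le2Ws_*$.*

Take a radial step of any radius $s\le S$, without a second attenuation. By (11), $d_y\le2W+m\varepsilon'\le3W$. The new order is at most $3W+L/2$.

It remains to reach one of these situations. Let $T_2\le T_1$ be the length of the initial interval on which the slope of $\pi$ exceeds $\lambda_2$. Between $T_2$ and $T_1$, the slopes of $\pi$ lie in $[\lambda_1,\lambda_2]$. Hence
$$\operatorname{gap}(T_1),\ \operatorname{gap}(T_2)\ \le\ W(T_1-T_2).$$
Also $T_1\le5LS/\lambda_1<6S$. Take $t=\min(t_\xi,3S)$. Let $t'$ be one of $T_1,T_2$ farthest from $t$, and put $\rho=|t'-t|$. Then $\operatorname{gap}(t')\le2W\rho$. If $t'>t$, then $t=t_\xi$, because $\min(t_\xi,T_1)<2S$. So (I) holds if $s_*<10^6\rho$.

Suppose instead that $10^6\rho\le s_*$. Then $t=t_\xi$, and
$$\operatorname{gap}(t)\le2L\rho\le2Ws_*/1000.$$
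If the exit has index at least $2$, then (II) holds.

If it has index $1$, add a term of value $t$ to $h$ so that $\xi(w-h)>t$. This does not change the disc of depth $t$. Set $t_1=\min(\xi(w-h),t+S)$ and $\rho_1=t_1-t>0$. If $\rho_1>s_*/1000$, then (I) holds for the radius $t_1$, with $t'=t$. Otherwise $\Gamma$ is cyclic and $\rho_1$ is smaller than its generator. So $t_1=\xi(w-h)\notin\Gamma$, and the exit of radius $t_1$ has index at least $2$. As $\operatorname{gap}(t_1)\le\operatorname{gap}(t)+L\rho_1\le2Ws_*$, situation (II) holds.

## Proof of attenuation

If there are no free coordinates, then $\mathcal V(R)=\{\eta\}$ and nothing is to be shown. We use induction on $m$.

A radial step, of cost at most $m\delta$, makes the order finite. Suppose that the order is at most $d$. If $d\le\varepsilon/2$, we are done by (d). If $\psi(v_{S_0})-\psi(\eta)\le\varepsilon S_0/2$, one more radial step gives order at most $\varepsilon/2$, and again we are done.

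Otherwise apply *"Decrease of order"* to $\frac{L-2W}d(\psi-\psi(\eta))$. Its tolerance is at most $2L\kappa/\varepsilon\le1/4$. The bound $d$ is multiplied by $994/998$, so this can happen only finitely often. Each time, the cost is at most $C''S$, while $\psi(\eta)$ increases by at least $\varepsilon S/10$. The total cost is therefore at most
$$10C''\,\frac{\sup\psi-\psi(\eta_R)}\varepsilon+2m\delta.$$
This proves attenuation.

## Real valuations

We prove the theorem when $\zeta$ has rank one. Write $\xi$ for the induced function on $O$, with kernel $\mathfrak q$. Choose a regular parameter $x_1\notin\mathfrak q$. The henselization of $O$ is then a chart $R$ with $m\le n-1$ free coordinates.

*If $\xi(f)<\infty$, then $f$ is a unit times a boundary monomial on a later chart.*

Attenuate $\min(v(f),\Lambda)$ with $\Lambda>\xi(f)$ and $\varepsilon<1/n$. Evaluation at $v_s$ for small $s$ gives $\operatorname{ord}\bar f\le m\varepsilon<1$.

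*If $\mathfrak q\ne0$, then some later chart $R'$ has a free coordinate $w$ with $x^aw\in\mathfrak qR'$ for some $a$.*

Since $k$ is perfect, there are $g\in\mathfrak q$ and a derivation $\partial$ with $\xi(\partial g)<\infty$. We may take $\partial$ from the basis dual to $(\operatorname{dlog}x,dy,\operatorname{dlog}u)$. Wedging $dg$ with the other forms of this basis shows that $v(\partial g)\ge v(g)-A(v)$.

Attenuate $\min(v(g),\Lambda)$ with $\varepsilon=2C_m$ and fixed $\delta$. The cost is at most $\Lambda/2+C_m\delta$. If $\eta(g)\ge\Lambda$ on the resulting chart, then $\xi(\partial g)\ge\Lambda/2-C_m\delta$, which fails for large $\Lambda$. For such $\Lambda$ we thus obtain
$$1\le d=\operatorname{ord}\bar g\le2mC_m<p.$$

Now Zariski's argument applies ${}^{\langle1\rangle}$. Up to a monomial and a unit, write $g=w^d+\sum_{i\ge2}a_iw^{d-i}$. Suppose that $t=\xi(w)<\infty$. By attenuation on $B$, arrange that each $a_i$ is a unit times a monomial or has $\eta(a_i)>dt$. Then perform the exit. The initial form of $g$ has no term in $w^{d-1}$, so it has no nonzero root of multiplicity $d$. Hence $d$ drops. It stays positive because $\xi(g)=\infty$. We must therefore reach a free coordinate with $\xi(w)=\infty$.

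At the kernel of $\xi$, our chart is ind-étale over $O_{\mathfrak q}$. So $bw\in\mathfrak qR'$ for some $b$ of finite value. Monomialize $b$ modulo $w$ by steps on $B$, and then dilate $w$ until $b$ itself is a unit times a monomial. This proves the assertion.

*Removal of the henselizations.* We have constructed a finite sequence $R=R_0\to\dots\to R_l$ of henselized blowups along $\xi$. Let $M$ be given. We claim that there are blowups $O=O_0\to\dots\to O_l$ along $\xi$, and an isomorphism $\widehat O_l\cong\widehat R_l$, with the following properties.

- The two images of each element of $O$ agree modulo $\mathfrak m^M$. So do suitable equations of the exceptional loci.
- The two homomorphisms to the valued field agree up to elements of value at least $M$.
- A prescribed regular system of parameters of $R_l$ corresponds to elements of $O_l$.

We use induction on $l$, with a larger $M$ at the preceding stage. The last property is obtained by approximating the parameters in $O_l$ and changing the isomorphism by an automorphism close to the identity. Apply it to parameters that define the next center $(z_1,z_2)$, where $\xi(z_1)\le\xi(z_2)$. The two homomorphisms then agree on $z_2/z_1$ up to value $M-\xi(z_1)>0$. They thus have the same center on the blowup, and the isomorphism extends to the new completions. This proves the claim.

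Let $z$ be the resulting parameters of $O_l$. If $\mathfrak q=0$, let $e$ be the exceptional equation. Then $fe$ is congruent modulo $\mathfrak m^M$ to a unit times a monomial $z^a$, whose value does not depend on $M$. For large $M$, (M) makes all monomials of degree $M$ proper multiples of $z^a$. Then $fe$ is a unit times a monomial, and so are the new exceptional equations.

If $\mathfrak q\ne0$, there is $g\in\mathfrak qO_l$ with $g\equiv x^aw$ modulo $\mathfrak m^M$, and $\xi(w)\ge M$. We produce a regular parameter in the strict transform of $\mathfrak q$. We may assume that $a\ne0$ and that the parameters other than $w$ have finite value. Substitute $w=x^aw'$. Then use (M) on the other parameters to make all former monomials of degree $M$ divisible by $x^{2a}x_1^2$. Now $g/x^{2a}$ is the required parameter.

Divide by this parameter and use induction on the dimension, replacing $f$ by its product with the exceptional equation. Blowups of the quotient lift by lifting their two parameters. We obtain $\mathfrak q=(z)$, with $fe$ congruent modulo $(z)$ to a unit times a monomial $\mu$ in the other parameters. Finally substitute $z=\mu^2z'$. This is a composition of blowups along $\xi$, after which $fe$ is a unit times a monomial. The theorem follows in rank one.

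## Valuations of any rank

We use induction on the rank of $\zeta$ ${}^{\langle6\rangle}$. Rank zero is trivial. Let $\zeta_1$ be the coarsening of rank one, and let $\mathfrak p\supset\mathfrak q$ be its center. Then $\zeta$ induces a valuation $\zeta_2$ of smaller rank on $\operatorname{Frac}(O/\mathfrak p)$.

*Let $t$ be a regular system of parameters of $O_{\mathfrak p}$. After blowups along $\zeta$ that do not change $O_{\mathfrak p}$, and after multiplication by units of $O_{\mathfrak p}$, the $t_i$ generate $\mathfrak p$ and belong to a regular system of parameters of $O$.*

Apply the induction hypothesis to $\mathfrak p$ and $\zeta_2$. We may then assume that $\mathfrak p$ is generated by a part $z$ of a regular system of parameters. Clear denominators and write $t=Xz$, with a matrix $X$ that is invertible at $\mathfrak p$.

Over the valuation ring of $\zeta_2$, the reduction of $X$ can be diagonalized by invertible matrices. Apply the induction hypothesis and (M) to $O/\mathfrak p$, and lift the blowups. These matrices and their inverses then have entries in $O/\mathfrak p$, and the diagonal entries are units times monomials $\mu_i$. After invertible linear changes of $t$ and $z$,
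$$t_i\equiv\mu_iz_i\pmod{\mathfrak p^2}.$$
Put $\mu=\prod\mu_i$ and substitute $z_i=(\mu^3/\mu_i)z_i'$. This is a composition of blowups along $\zeta$, since the value of each $z_i$ exceeds every multiple of the value of $\mu$. Now $t_i/\mu^3\equiv z_i'$ modulo $(z')^2$. Undoing the linear change of $t$ proves the assertion.

Hence every blowup of $O_{\mathfrak p}$ along $\zeta_1$ is induced by a sequence of blowups of $O$ along $\zeta$. Apply *"Real valuations"* to $O_{\mathfrak p}$, and then the assertion once more. We obtain parameters $t$ that generate $\mathfrak p$, some of which generate $\mathfrak q$. Moreover,
$$fe\equiv t^ag\pmod{\mathfrak q},\qquad g\in O\setminus\mathfrak p,$$
where $e$ is the exceptional equation and $t^a$ involves only the $t_i$ outside $\mathfrak q$.

Apply the induction hypothesis to $g$ in $O/\mathfrak p$, and lift the blowups. Modulo $\mathfrak p$, the product of $g$ and the new exceptional equation becomes a unit times a monomial $\mu$. After the substitution $t=\mu^2t'$, this holds in $O$ itself. Thus $fe$ is a unit times a monomial modulo $\mathfrak q$. The last substitution of the preceding section completes the proof of the theorem.

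## Appendix

The following notes indicate the sources of the ideas used.

(1) *Steps.* These are Zariski's Perron transforms [Za], decomposed into blowups by (M). The reduction of orders below $p$ by a Tschirnhaus transformation also follows Zariski; compare [CM].

(2) *Log discrepancy.* Its relation to the Cartier operator is developed in [Ca]. The value of a differential form is a case of the Kähler seminorm of [Te2]. Extracting roots by $\operatorname{Tr}$ is the construction of test ideals in [BMS].

(3) *Potentials.* Approximation by functions up to a multiple of the log discrepancy is modeled on Demailly's approximation [De] and its valuative form [BFJ]. The word attenuation comes from the theorem on plane currents in [FJ], as does the use of slopes along trees.

(4) *Descent.* The function $\Psi$ plays the role of the coefficient ideal of [Hi, EH], and $w=h$ that of the osculating hypersurface of [EH]. The determinants are analogues of subresultants.

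(5) *Decrease of order.* The expectation that the error is small relative to the order for large $p$ comes from Moh's bound [Mo]. That bound concerns a single blowup, and its increases can accumulate [HP]. The estimate of the cost controls the accumulation here.

(6) *Rank.* The reduction follows the method of Zariski and of Novacoski–Spivakovsky [NS], with attention to the regularity of the centers.

## References

[Ab] Abhyankar, S.: Resolution of singularities of embedded algebraic surfaces. Academic Press 1966.

[Be] Berkovich, V.: Spectral theory and analytic geometry over non-Archimedean fields. Amer. Math. Soc. 1990.

[BFJ] Boucksom, S., Favre, C., Jonsson, M.: Valuations and plurisubharmonic singularities. Publ. RIMS 44 (2008).

[BMS] Blickle, M., Mustaţă, M., Smith, K.: Discreteness and rationality of F-thresholds. Michigan Math. J. 57 (2008).

[Ca] Canton, E.: Berkovich log discrepancies in positive characteristic. arXiv:1711.03002.

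[CJS] Cossart, V., Jannsen, U., Saito, S.: Desingularization: invariants and strategy. Lecture Notes in Math. 2270, Springer 2020.

[CM] Cutkosky, S. D., Mourtada, H.: Defect and local uniformization. arXiv:1711.02726.

[CP1] Cossart, V., Piltant, O.: Resolution of singularities of threefolds in positive characteristic I. J. Algebra 320 (2008).

[CP2] Cossart, V., Piltant, O.: Resolution of singularities of arithmetical threefolds. J. Algebra 529 (2019).

[CPS] Cossart, V., Piltant, O., Schober, B.: Principalization of ideals using desingularization. arXiv:2611.36073.

[Cu] Cutkosky, S. D.: Local uniformization of Abhyankar valuations. arXiv:2003.06374.

[De] Demailly, J.-P.: Regularization of closed positive currents and intersection theory. J. Algebraic Geom. 1 (1992).

[EH] Encinas, S., Hauser, H.: Strong resolution of singularities in characteristic zero. Comment. Math. Helv. 77 (2002).

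[FJ] Favre, C., Jonsson, M.: Valuative analysis of planar plurisubharmonic functions. Invent. Math. 162 (2005).

[Go] Goward, R.: A simple algorithm for principalization of monomial ideals. Trans. Amer. Math. Soc. 357 (2005).

[Hi] Hironaka, H.: Resolution of singularities of an algebraic variety over a field of characteristic zero. Ann. Math. 79 (1964).

[HP] Hauser, H., Perlega, S.: Cycles of singularities appearing in the resolution problem in positive characteristic. J. Algebraic Geom. 28 (2019).

[KK] Knaf, H., Kuhlmann, F.-V.: Abhyankar places admit local uniformization in any characteristic. Ann. Sci. Éc. Norm. Sup. 38 (2005).

[Mo] Moh, T. T.: On a stability theorem for local uniformization in characteristic $p$. Publ. RIMS 23 (1987).

[NS] Novacoski, J., Spivakovsky, M.: Reduction of local uniformization to the rank one case. arXiv:1204.4751.

[PS] Perry, A., Schreieder, S.: Resolution of singularities in large characteristic. In: Report on the first Jane Street Math+AI Workshop. arXiv:2612.50916.

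[Ro] Robinson, A.: Complete theories. North-Holland 1956.

[Te1] Temkin, M.: Inseparable local uniformization. J. Algebra 373 (2013).

[Te2] Temkin, M.: Metrization of differential pluriforms on Berkovich analytic spaces. In: Nonarchimedean and tropical geometry, Springer 2016.

[Ti] Tian, C.: Resolution of singularities in positive characteristic: Frobenius–Hasse towers and exceptional-history descent. arXiv:2608.20066.

[Za] Zariski, O.: Local uniformization on algebraic varieties. Ann. Math. 41 (1940).
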